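# The sharp Hörmander–Mikhlin theorem for semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Mikhlin conditions imply complete $L_p$-boundedness in the group von Neumann algebra of a semisimple Lie group $G$. Let $1/q=|1/p-1/2|$. The condition of order $k$ with weight $\ell$ suffices if and only if $k>\dim G/q$ and $\ell^{-k}$ is $q$-integrable at infinity. This holds for general weights in higher rank and for exponential weights in rank one. It improves the theorems of Parcet–Ricard–de la Salle and of Conde-Alonso–González-Pérez–Parcet–Tablate to their optimal form, and solves the Calderón–Torchinsky problem for $\mathrm{SL}_n(\mathbf R)$. Rank one requires a second result, on symbols with no decay: smooth functions on the boundary $G/P$ are completely bounded $L_p$-multipliers for all $1<p<\infty$.

## Introduction

The Hörmander–Mikhlin theorem deduces the $L_p$-boundedness of a Fourier multiplier on $\mathbf R^D$ from the estimates $|\xi|^{|\gamma|}|\partial^\gamma m(\xi)|\lesssim1$ for $|\gamma|\le k$. Calderón and Torchinsky [CT] showed that $k>D|1/p-1/2|$ is enough, and their Sobolev condition fails in the limiting case [Sl]. We look for the exact threshold when the frequency space is a semisimple Lie group. Two things must then be determined: the order $k$, and the weight that replaces $|\xi|$ at infinity.

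Throughout, $G$ is a connected noncompact semisimple Lie group with finite center, and $D=\dim G$. The multiplier $T_m$ acts on $a=\int\widehat a(g)\lambda(g)\,dg$ by multiplying $\widehat a$ by $m$. We write $\|m\|_{M_p}$ for its completely bounded norm on the noncommutative space $L_p(\mathcal L(G))$, and we always set
$$\frac1q=\Big|\frac1p-\frac12\Big|.$$
Fix an Iwasawa decomposition $G=KAN$, with closed positive chamber $\mathfrak a^+$, half sum of positive roots $\rho$ and minimal parabolic subgroup $P$. Define $H(g)\in\mathfrak a^+$ by $g\in Ke^{H(g)}K$. Let $|g|$ be the distance from $g$ to $e$ in a left-invariant Riemannian metric. Let $d^\gamma$ denote an ordered product of $|\gamma|$ left-invariant vector fields from a fixed basis of $\mathfrak g$.

A *weight* is a function $\ell$ on $G$ such that
$$\ell(g)\approx|g|\quad(|g|\le1),\qquad \ell(g)\approx e^{\psi(H(g))}\quad(|g|\ge1),$$
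where $\psi\ge0$ is Lipschitz on $\mathfrak a^+$. It is *exponential* if $\psi$ is positively homogeneous, as happens for powers of matrix norms. The Mikhlin condition for $m\in\mathcal C^k(G\setminus\{e\})$ is
$$\ell(g)^{|\gamma|}\,|d^\gamma m(g)|\le C_{\rm hm}\qquad\text{for all }|\gamma|\le k.\tag{$\star$}$$

Parcet, Ricard and de la Salle [PRS] proved that $(\star)$ suffices on $\mathrm{SL}_n(\mathbf R)$ for all $1<p<\infty$, with $k=[n^2/2]+1$ and $\ell(g)=\lfloor g\rfloor:=\max\{\|g-e\|,\|g^{-1}-e\|\}$. They asked whether order $[s]+1$ suffices when $|1/p-1/2|<s/n^2$ [PRS, Section 5.C].

Conde-Alonso, González-Pérez, Parcet and Tablate [CGPT2] reached $k=[D/2]+1$ for simple groups, under a hypothesis which excludes $\mathrm{SL}_2(\mathbf R)$. Their weight $L_G$ grows like $\|\mathrm{Ad}_g\|^{\mathrm d_G/[(D+1)/2]}$, where $\mathrm d_G$ is the volume growth exponent of $\mathrm{Ad}$-balls. They suggested that it might be optimal. For $K$-biinvariant symbols, Caspers [Ca] found that less decay is needed: Sobolev conditions in $L_r(G)$ with $r<q$ are enough.

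**I. Main results.** Our first theorem gives a necessary and sufficient condition.

**Theorem A.** *Let $1<p\ne2<\infty$, let $k\ge0$ be an integer and let $\ell$ be a weight. If $G$ has real rank one, assume that $\ell$ is exponential. The following are equivalent.*

i) *There is a constant $C$ such that $\|m\|_{M_p}\le C\,C_{\rm hm}$ for every $m$ satisfying $(\star)$.*

ii) *$k>D/q$ and $\int_{|g|\ge1}\ell(g)^{-kq}\,dg<\infty$.*

By the closed graph theorem, when ii) fails some symbol satisfies $(\star)$ and is not completely $L_p$-bounded. The assumption in rank one cannot be dropped, see Section 4.

To cover all $1<p<\infty$, one needs exactly $k\ge D/2$ and $\ell^{-k}\in L_{2+\varepsilon}$ at infinity for every $\varepsilon>0$. For instance, $\ell^{-k}=e^{-\rho(H(g))}$ is admissible. In [CGPT2] one can therefore take $k=[(D+1)/2]$, replace $L_G$ at infinity by its square root, and remove the hypothesis on $G$. For this order, no smaller power of $L_G$ works.

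On $\mathrm{SL}_n(\mathbf R)$ we have $2\rho(H)\le[n^2/2]\max_i|H_i|$, with equality on a ray. Theorem A then reads as follows.

**Corollary.** *Let $n\ge2$, $k\ge1$ and $\tau>0$. Let $\ell(g)=\lfloor g\rfloor$ when $\lfloor g\rfloor\le1$, and $\ell(g)=\lfloor g\rfloor^\tau$ otherwise. Condition $(\star)$ on $\mathrm{SL}_n(\mathbf R)$ implies complete $L_p$-boundedness, for a given $1<p<\infty$, if and only if*
$$\Big|\frac1p-\frac12\Big|<\min\Big\{\frac{k}{n^2-1},\ \frac{k\tau}{[n^2/2]}\Big\}.$$

Thus the main theorem of [PRS] holds with $k=[n^2/2]$ and $\tau=1/2$. For $\tau=1$ the exact range is $|1/p-1/2|<k/(n^2-1)$, which answers the question above affirmatively.

In higher rank, $(\star)$ and ii) force $m$ to have a limit at infinity. In rank one, $m$ may have nonconstant boundary values. Let $Q=m_\alpha+2m_{2\alpha}$, where $\alpha$ is the indivisible positive root and $m_\alpha,m_{2\alpha}$ are the multiplicities. For a function $f$ on $G/P$, put
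$$\widetilde f(g)=f(gP),\qquad \mathcal Pf(g)=\int_Kf(g\kappa P)\,d\kappa .$$

**Theorem B.** *Let $G$ have real rank one and $1<p<\infty$. Assume that $f$ is smooth, or that it is $\beta$-Hölder in the sense of (2.1) with $Q/q<\beta<1$. Then $\widetilde f$ and $\mathcal Pf$ are completely bounded $L_p$-multipliers.*

For example, on $\mathrm{SL}_2(\mathbf R)$ every smooth function of the line spanned by the first column is a multiplier for all $1<p<\infty$.

**II. Structure of the proof.**

a) *Sobolev conditions.* Near the identity we interpolate the Schur multiplier theorem of [CGPT1], following [CGPT2]. Away from it we use a noncommutative form of Hahn's theorem on $L_q*L_{q'}$ [Ha]. These steps are short.

b) *An approximate Cotlar identity.* Schur multiplier bounds do not transfer to Fourier multipliers on nonamenable groups [GPPW], so Theorem B must be proved in the group algebra. Mei and Ricard [MR] introduced Cotlar's identity on free groups; see [GPX, Me] for developments involving tree-like and hyperbolic geometry. For our symbols the identity has an error term which is not compactly supported. We factorize this error in horospherical coordinates, which were used for Herz–Schur multipliers in [CH].

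c) *Random symbols.* The necessity of the integral condition comes from random signs on the cells of $G/K$. The noncommutative Khintchine inequality reduces it to a multiparameter Hardy inequality on a maximal unipotent subgroup.

## 1. Sobolev conditions

The norm $\|m\|_{M_p}$ is invariant under translations of $m$, under $m\mapsto m^*$ with $m^*(g)=\overline{m(g^{-1})}$, and under $p\mapsto p'$. It is log-convex in $1/p$. It equals $\|m\|_\infty$ for $p=2$, and is at most the Fourier algebra norm for $p=\infty$. **From now on, $p>2$.** We use three published results.

**(T1)** [CS], [LdlS, Theorem 1.19]. Let $m$ be continuous, and let $x\mapsto g_x$ and $z\mapsto h_z$ be continuous maps from Radon measure spaces to $G$. The Schur multiplier with symbol $m(g_x^{-1}h_z)$ has cb-norm at most $\|m\|_{M_p}$ on the Schatten classes $S_p$ and $S_{p'}$. On $\mathbf R^D$, Fourier and Herz–Schur multipliers have equal cb-norms.

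**(T2)** [PRS, Theorem 1.4]. Let $p_0$ be an even integer and $\Sigma$ a neighborhood of $e$. For $m$ supported close enough to $e$, the norm $\|m\|_{M_{p_0}}$ is dominated by the cb-norm of the Schur multiplier $m(gh^{-1})$ on $S_{p_0}(L_2(\Sigma))$.

**(T3)** [CGPT1, Theorem A′]. Let $\sigma>D/2$, and let $\varphi$ be a smooth function supported in an annulus of $\mathbf R^D$ with $\sum_j\varphi(2^j\xi)=1$ for $\xi\neq0$. The cb-norm of a Schur multiplier $M$ on $S_p(L_2(\mathbf R^D))$ is dominated by
$$\sup_{j\in\mathbf Z,\ x\in\mathbf R^D}\ \|\varphi\, M(x,x+2^{-j}\cdot)\|_{H^\sigma}+\|\varphi\, M(x+2^{-j}\cdot,x)\|_{H^\sigma},$$
where $H^\sigma$ is the $L_2$-Sobolev space.

### 1.1. The singularity

**Proposition 1.1.** *Let $k>D/q$. If $m$ satisfies $(\star)$ and is supported in a small enough neighborhood of $e$, then $\|m\|_{M_p}\lesssim C_{\rm hm}$.*

**Proof.** Let $C_{\rm hm}=1$ and $\dot m=m\circ\exp$. Choose an even $p_0>p$ and $\sigma>D/2$ such that $\theta\sigma<k$, where $\theta=(\frac12-\frac1p)/(\frac12-\frac1{p_0})$. This is possible because $\theta\to2/q$ as $p_0\to\infty$.

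Every symbol of small support satisfies
$$\|m\|_{M_{p_0}}\lesssim\sup_j\|\varphi\,\dot m(2^{-j}\cdot)\|_{H^\sigma}.\tag{1.1}$$
To see this, apply (T2) and (T3) to $\chi(x)\chi(y)m(e^xe^{-y})$, where $\chi$ is a cutoff near $0\in\mathfrak g$. The changes of variables which occur are $\xi\mapsto\pm2^j\log(e^{x+2^{-j}\xi}e^{-x})$. They fix $0$, and they and their inverses have uniformly bounded derivatives. Hence they preserve $H^\sigma$ uniformly.

The functions $u_j=\varphi\,\dot m(2^{-j}\cdot)$ are bounded in $\mathcal C^k$. Multiply their Littlewood–Paley pieces by a fixed annular cutoff equal to $1$ on $\operatorname{supp}\varphi$. This gives $u_j=\sum_{l\ge0}u_{j,l}$ with
$$\|u_{j,l}\|_\infty\lesssim2^{-lk},\qquad\|u_{j,l}\|_{H^\sigma}\lesssim2^{l(\sigma-k)}.$$
Define $m_l$ by $\dot m_l=\sum_ju_{j,l}(2^j\cdot)$. Interpolating between $p=2$ and (1.1) gives $\|m_l\|_{M_p}\lesssim2^{l(\theta\sigma-k)}$, which is summable. ∎

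### 1.2. Integrable symbols

**Proposition 1.2.** *If $k>D/q$ and $m\in\mathcal C^k(G)$, then $\|m\|_{M_p}\lesssim\sum_{|\gamma|\le k}\|d^\gamma m\|_{L_q(G)}$.*

**Proof.** Put $u\diamond v(g)=\int u(gh)v(h)\,dh$. Its $M_2$-norm is at most $\|u\|_\infty\|v\|_1$. Its $M_\infty$-norm is at most $\|u\|_2\|v\|_2$, since it is a coefficient of the regular representation. Interpolating the trilinear map $(u,v,a)\mapsto T_{u\diamond v}a$ gives
$$\|u\diamond v\|_{M_p}\le\|u\|_q\|v\|_{q'}.$$
For $X\in\mathfrak g$, Taylor's formula reads
$$m(g)=\sum_{i<k}\frac{(-1)^i}{i!}\partial_X^im(ge^X)+\frac{(-1)^k}{(k-1)!}\int_0^1t^{k-1}\partial_X^km(ge^{tX})\,dt .$$
Average over $X$ in a small ball. The average of $\partial_X^im(ge^{tX})$ has the form $\sum_{|\gamma|=i}d^\gamma m\diamond v_{t,\gamma}$. Here $|v_{t,\gamma}|\lesssim t^{-D}$, and the support of $v_{t,\gamma}$ has measure $\lesssim t^D$. Thus $\|v_{t,\gamma}\|_{q'}\lesssim t^{-D/q}$, and $\int_0^1t^{k-1-D/q}dt<\infty$. ∎

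## 2. Boundary multipliers

In this section $G$ has real rank one. Let $a_t=\exp(tH_0)$ with $\alpha(H_0)=1$, so that $Q=2\rho(H_0)\ge1$. Let $V$ be the unipotent group opposite to $N$. The dilations $\delta_tn=a_{-t}na_t$ of $V$ have Jacobian $e^{Qt}$. Fix a symmetric subadditive norm on $V$ with $|\delta_tn|_V=e^t|n|_V$.

Let $\xi_0=eP$, and let $\iota\in K$ satisfy $\iota a_t\iota^{-1}=a_{-t}$. We identify $V$ with the open cell $V\xi_0$, whose complement is the point $\infty=\iota\xi_0$. On $V$, the $K$-invariant probability measure $\nu$ of $G/P$ has density $\approx(1+|n|_V)^{-2Q}$. A continuous function $f$ on $G/P$ is *$\beta$-Hölder* if
$$|f(\kappa n\xi_0)-f(\kappa\xi_0)|\lesssim|n|_V^\beta\qquad(\kappa\in K,\ n\in V).\tag{2.1}$$

### 2.1. An approximate Cotlar identity

Let $f$ be continuous on $G/P$. For $x\in G$, put $f_x(\zeta)=f(x^{-1}\zeta)$ and $\nu_x=x_*\nu$, so that $\nu_y(f_x)=\mathcal Pf(x^{-1}y)$. Define
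$$\Phi_f(x,y,\zeta)=\big(f_x(\zeta)-\nu_y(f_x)\big)\,\overline{\big(f_y(\zeta)-\nu_x(f_y)\big)}.$$
This function is invariant under the diagonal action of $G$.

We measure functions $\Phi$ on $G\times G\times V$ in the Haagerup norm of multilinear Schur multipliers [JTT]:
$$|||\Phi|||=\inf\ \sup_x\|R(x)\|\,\sup_\zeta\|B(\zeta)\|\,\sup_y\|C(y)\|.$$
The infimum runs over Borel factorizations $\Phi=R(x)B(\zeta)C(y)$ into a row, a matrix and a column on $\ell_2$. Direct sums and tensor products of factorizations give the following properties.

- The norm is complete, submultiplicative, and invariant under $\Phi\mapsto\overline{\Phi(y,x,\zeta)}$.
- If $\Phi$ is supported in $\bigcup_i E_i\times F_i\times V$, where the $E_i$ are disjoint and so are the $F_i$, its norm is the supremum of the norms of these blocks.
- Let $\phi$ be a Hilbert space valued function of one of the variables, and $\Lambda$ a linear functional depending on another. Then $|||\Lambda(\phi)|||\le\sup\|\Lambda\|\sup\|\phi\|$.

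**Lemma 2.1.** *If $p$ is a power of $2$, then $\|\mathcal Pf\|_{M_p}\le\|\widetilde f\|_{M_p}\lesssim_p\|f\|_\infty+|||\Phi_f|||^{1/2}$.*

**Proof.** The first inequality holds for every $p$, because $u=\mathcal Pf$ is an average of right translates of $\widetilde f$.

All operators below may have matrix coefficients. For $a,b\in L_2$, define $E(a,b)$ by its Fourier transform
$$\widehat{E}(y)=\int_G\Phi_f(e,y,z\xi_0)\,\widehat a(z)\,\widehat b(y^{-1}z)^*\,dz .$$
We claim that
$$\|E(a,b)\|_s\le|||\Phi_f|||\,\|a\|_{2s}\|b\|_{2s}\qquad(1\le s\le\infty).\tag{2.2}$$
Fix a factorization of $\Phi_f$. By invariance, $\Phi_f(e,y,z\xi_0)=R(z^{-1})B(\xi_0)C(z^{-1}y)$. Hence $E(a,b)=\sum_ia_ib_i^*$, where
$$\widehat a_i(z)=R_i(z^{-1})\widehat a(z),\qquad\widehat b_i(z)=\overline{(B(\xi_0)C(z^{-1}))_i}\,\widehat b(z).$$
The Cauchy–Schwarz inequality and Plancherel's theorem give the case $s=1$.

For $s=\infty$, take $a,b\in L_2\cap L_\infty$ and represent $a$ by the kernel $\widehat a(x^{-1}z)$ on $L_2(G)$. Invariance gives
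$$\widehat E(x^{-1}y)=\int_GR(x)\,\widehat a(x^{-1}z)\,B(z\xi_0)\,\widehat b(y^{-1}z)^*\,C(y)\,dz .$$
This is the kernel of $R(a\otimes1)B(b^*\otimes1)C$, where $R,B,C$ act as multiplication operators. The case $s=\infty$ follows, and bilinear interpolation proves (2.2).

Let $T=T_{\widetilde f}$ and let $\widehat a$ be continuous with compact support. Expanding $\Phi_f$ gives
$$(Ta)(Ta)^*=T_u\big(a(Ta)^*\big)+T_{u^*}\big((Ta)a^*\big)-T_uT_{u^*}(aa^*)+E(a,a).$$
Let $s\ge2$ and $c_s=\|\widetilde f\|_{M_s}$, and normalize $\|a\|_{2s}=1$. The quantity $\|Ta\|_{2s}$ is finite and satisfies
$$\|Ta\|_{2s}^2\le2c_s\|Ta\|_{2s}+c_s^2+|||\Phi_f|||.$$
Thus $c_{2s}\le3c_s+|||\Phi_f|||^{1/2}$. Iterate, starting from $c_2=\|f\|_\infty$. ∎

### 2.2. Factorization of the error

Fix $r=\dim V+1$. For an integer $j\ge0$, smoothness of $f$ at scale $e^{-j}$ is measured by
$$\|f\|_{(j)}=\max_{|\gamma|\le r}\ \sup_{\kappa\in K}|d^\gamma\widetilde f(\kappa a_j)|.$$
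Let $\mathcal H_0$ be the $L_2$-Sobolev space of order $r$ on $V$, defined by left-invariant derivatives. Define $\mathcal H_s$ by $\|\phi\|_{\mathcal H_s}=\|\phi\circ\delta_s\|_{\mathcal H_0}$. Sobolev's embedding and rescaling give, for $\|\phi\|_{\mathcal H_s}\le1$,
$$|\phi(\zeta)|\lesssim1,\qquad|\phi(\zeta)-\phi(\zeta')|\lesssim e^{-s}|\zeta^{-1}\zeta'|_V,\qquad\|\phi\|_{L_2(V)}\le e^{Qs/2}.\tag{2.3}$$
Write $x\in G$ as $x=n_xa_{-t}\kappa$ with $n_x\in V$ and $\kappa\in K$, and let $h_x$ be the integer part of $t$.

**Lemma 2.2.** *Let $\|f\|_{(j)}\le1$. There is a decomposition $f_x=f(x^{-1}\infty)+\sum_{l\ge0}f_{x,l}$ on $V$, Borel in $x$, such that $f_{x,l}$ is supported in $\{|n_x^{-1}\zeta|_V\lesssim e^{h_x+l}\}$ and*
$$\|f_{x,l}\|_{\mathcal H_{h_x+l-j}}\lesssim\varepsilon_l:=e^{Qj/2}\min\{1,e^{j-l}\}.$$

**Proof.** We first show that, for $c$ and $b$ in compact subsets of $G$ and $P$ respectively,
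$$|d^\gamma\widetilde f(ca_tb)|\lesssim e^{j-t}\qquad(t\ge j,\ 1\le|\gamma|\le r).\tag{2.4}$$
The conjugations $b\mapsto a_{-t}ba_t$, $t\ge0$, keep compact subsets of $P$ bounded. By the Iwasawa decomposition we may therefore assume $c\in K$. For $g$ near $e$, write $bg\in v(g)P$, where $v(g)\in V$ is smooth and $v(e)=e$. Then $\widetilde f(ca_tbg)=\widetilde f(ca_j\,\delta_{j-t}v(g))$, and the chain rule gives (2.4).

After a translation and a dilation of $V$, it suffices to decompose $F(n)=f(\kappa n\xi_0)-f(\kappa\infty)$ for $\kappa\in K$. Let $1+|n_0|_V\approx e^l$. We claim that the function
$$n\mapsto F(n_0\,\delta_{l-j}n)=\widetilde f(\kappa n_0a_{j-l}\,n)-f(\kappa\infty)$$
and its derivatives up to order $r$ are $O(\min\{1,e^{j-l}\})$ at $n=e$.

For $|n_0|_V\le1$ this follows from (2.4) with $t=j$. Otherwise $n_0=\delta_ln_1$, with $n_1$ in a compact subset of $V\setminus\{e\}$. The Bruhat decomposition gives $n_1=\iota n_2b$, with $n_2\in V$ and $b\in P$ bounded. Therefore
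$$\kappa n_0a_{j-l}=\big(\kappa\iota\,\delta_{-l}n_2\big)\,a_{l+j}\,\big(a_{-j}ba_j\big).$$
By (2.4), the derivatives of positive order are $O(e^{-l})$. Moreover
$$F(n_0)=\widetilde f(\kappa\iota a_j\,\delta_{j-l}n_2)-\widetilde f(\kappa\iota a_j).$$
This is always bounded, and it is $O(e^{j-l})$ for $l\ge j$ by (2.4) and the mean value theorem. The claim is proved.

Now multiply $F$ by a smooth partition of unity adapted to the sets $1+|n|_V\approx e^l$. After composition with $\delta_{l-j}$, the $l$-th piece has support of measure $\lesssim e^{Qj}$. The claim bounds its derivatives, and the lemma follows. ∎

**Proposition 2.3.** *We have $|||\Phi_f|||\lesssim(1+j)^3e^{Qj}\|f\|_{(j)}^2$.*

**Proof.** Let $\|f\|_{(j)}=1$. The constants in Lemma 2.2 cancel in $\Phi_f$. Hence $\Phi_f=\sum\Phi_{l,l',i}$, summed over $l,l'\ge0$ and $i\in\mathbf Z$, where
$$\Phi_{l,l',i}=\mathbf 1_{h_x+l=h_y+l'+i}\ \big(f_{x,l}(\zeta)-\nu_y(f_{x,l})\big)\overline{\big(f_{y,l'}(\zeta)-\nu_x(f_{y,l'})\big)}.$$
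We shall prove
$$|||\Phi_{l,l',i}|||\lesssim\varepsilon_l\varepsilon_{l'}\min\{1,e^{(j+l-i)/2}\}\qquad(i\ge0).\tag{2.5}$$
The case $i<0$ is symmetric. Summing then gives the bound $\sum_{l,l'}\varepsilon_l\varepsilon_{l'}(1+j+l+l')\lesssim(1+j)^3e^{Qj}$.

By the block property we may fix $h_x$, and hence $h_y$. Put $s=h_x+l-j$ and $s'=h_y+l'-j=s-i$. By (2.3), evaluations and probability measures are uniformly bounded functionals on $\mathcal H_s$ and $\mathcal H_{s'}$. So the two factors of $\Phi_{l,l',i}$ have norms $\lesssim\varepsilon_l$ and $\lesssim\varepsilon_{l'}$. It remains to obtain the exponential gain.

The density of $\nu_x$ has $L_2$-norm $\lesssim e^{-Qh_x/2}$. By (2.3),
$$|||\nu_x(f_{y,l'})|||\lesssim\varepsilon_{l'}e^{Q(s'-h_x)/2}=\varepsilon_{l'}e^{Q(l-j-i)/2}.$$
Since $Q\ge1$, the part of $\Phi_{l,l',i}$ containing this term satisfies (2.5).

The remaining part is $(f_{x,l}(\zeta)-\nu_y(f_{x,l}))\overline{f_{y,l'}(\zeta)}$. Take a maximal $e^{s'+j}$-separated set of points $c\in V$, and let $c(y)$ be one nearest to $n_y$. The function $f_{y,l'}$ is supported in a ball $B_{c(y)}$ with center $c(y)$ and radius $\approx e^{s'+j}$. These balls have bounded overlap. We may therefore replace the first factor by
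$$\mathbf 1_{B_{c(y)}}(\zeta)\big(f_{x,l}(\zeta)-f_{x,l}(c(y))\big)+\big(f_{x,l}(c(y))-\nu_y(f_{x,l})\big).$$

To factorize the first summand, take $f_{x,l}\in\mathcal H_s$ as the row and the basis vector $e_{c(y)}$ as the column. Let the matrix send $e_c$ to $\mathbf 1_{B_c}(\zeta)(\mathrm{ev}_\zeta-\mathrm{ev}_c)\in\mathcal H_s^*$. It has boundedly many nonzero columns, each of norm $\lesssim e^{s'+j-s}=e^{j-i}$. So this summand has norm $\lesssim\varepsilon_le^{j-i}$.

For the second summand, (2.3) and the decay of the density of $\nu$ give
$$\|\mathrm{ev}_{c(y)}-\nu_y\|_{\mathcal H_s^*}\lesssim\int_V\big(e^{-s}|c(y)^{-1}\zeta|_V\big)^{1/2}d\nu_y(\zeta)\lesssim e^{(j-i)/2}.$$
Here we used $h_y\le s'+j$. This proves (2.5). ∎

### 2.3. Proof of Theorem B

**Lemma 2.4.** *Let $f$ be $\beta$-Hölder with $0<\beta<1$. If $g\in\kappa a_tK$ with $\kappa\in K$ and $t\ge0$, and if $|\gamma|\ge1$, then*
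$$|\mathcal Pf(g)-f(\kappa\xi_0)|+|d^\gamma\mathcal Pf(g)|\lesssim_\gamma e^{-\beta t}.$$

**Proof.** By (2.1),
$$\int|f(g\zeta)-f(\kappa\xi_0)|\,d\nu(\zeta)\lesssim e^{-\beta t}\int_V|n|_V^\beta\,d\nu(n)\lesssim e^{-\beta t}.$$
The density $d\nu_h/d\nu$ is smooth on $G\times G/P$. Differentiating it at $h=e$ shows that $d^\gamma\mathcal Pf(g)$ is the integral of $f(g\zeta)$ against a fixed bounded function of mean zero. Both estimates follow. ∎

**Proof of Theorem B.** Let $p_0>p$ be a power of $2$, and $\theta=(\frac12-\frac1p)/(\frac12-\frac1{p_0})$. Lemma 2.1, Proposition 2.3 and interpolation with $p=2$ give
$$\|\widetilde f\|_{M_p}\lesssim\big((1+j)^3e^{Qj}\big)^{\theta/2}\|f\|_{(j)}.\tag{2.6}$$
For smooth $f$, take $j=0$.

For $\beta$-Hölder $f$, put $u(g)=\mathcal Pf(g)-\mathcal Pf(ga_{-1})$, and define $f_j$ on $G/P$ by $f_j(\kappa\xi_0)=u(\kappa a_j)$. By Lemma 2.4, $f=\mathcal Pf(e)+\sum_{j\ge1}f_j$ uniformly, and $u$ and its derivatives are $O(e^{-\beta j})$ on $Ka_j$.

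For $n\in V$, write $n\in K\,b(n)$ with $b(n)\in AN$. Then
$$\widetilde f_j(\kappa a_jn)=u\big(\kappa a_j\cdot n\,a_{-j}\,b(\delta_{-j}n)^{-1}a_j\big).$$
The map $n\mapsto n\,a_{-j}b(\delta_{-j}n)^{-1}a_j$ fixes $e$, and its derivatives there are bounded uniformly in $j$. Since $\widetilde f_j$ is right $P$-invariant, we get $\|f_j\|_{(j)}\lesssim e^{-\beta j}$.

Choose $p_0$ so large that $Q\theta/2<\beta$. Then the bounds (2.6) for the functions $f_j$ are summable. The symbol $\mathcal Pf$ is an average of translates of $\widetilde f$, so it is bounded too. ∎

## 3. Proof of Theorem A

Put $w(H)=e^{-k\psi(H)}$. The Haar measure in Cartan coordinates has density $\prod_{\alpha>0}(\sinh\alpha(H))^{m_\alpha}$, and $\psi$ is Lipschitz. So the integral condition in ii) is equivalent to
$$\int_{\mathfrak a^+}w(H)^qe^{2\rho(H)}\,dH<\infty.\tag{3.1}$$
In particular, it implies $w(H)=o(e^{-2\rho(H)/q})$.

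### 3.1. Sufficiency

Assume ii) and $C_{\rm hm}=1$. By Proposition 1.1 we may subtract from $m$ a smooth truncation near $e$. The remainder $u\in\mathcal C^k(G)$ is bounded and satisfies
$$|d^\gamma u(g)|\lesssim w(H(g))\tag{3.2}$$
for $|\gamma|=k$. Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, each $d^\gamma$ of positive order is a linear combination of operators $d^{\gamma'}$ of order $|\gamma|+1$. Hence (3.2) holds for $1\le|\gamma|\le k$.

We next find the boundary values of $u$, refining [PRS, Lemma 3.7]. For $H,H'\in\mathfrak a^+$ we have $\rho(H')\gtrsim|H'|$. Integrating along a segment gives
$$|u(\kappa e^{H+H'})-u(\kappa e^H)|\lesssim e^{-2\rho(H)/q}.$$
By the Cauchy criterion, $u(\kappa e^H)$ converges uniformly to a limit $f(\kappa)$ as $H\to\infty$ in $\mathfrak a^+$. Fix $H_0$ in the interior of $\mathfrak a^+$. Since $K$ is compact and connected,
$$|u(\kappa e^H\kappa')-f(\kappa)|\lesssim\omega(H):=\int_0^\infty w(H+tH_0)\,dt\qquad(\kappa,\kappa'\in K).\tag{3.3}$$
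Translation by $tH_0$ has norm at most $e^{-2t\rho(H_0)/q}$ on $L_q(\mathfrak a^+,e^{2\rho}dH)$. So $\omega$ also satisfies (3.1). Consequently, **if $f$ is constant, Proposition 1.2 applies to $u-f$ and i) follows.**

By (3.3), $f$ is right invariant under the centralizer $K_H$ in $K$ of any nonzero $H\in\mathfrak a^+$. Extend $f$ to a right $AN$-invariant function $\widetilde f$ on $G$. It is then right invariant under each parabolic subgroup $K_HAN$, and in particular under $P$. In rank at least two these subgroups generate $G$, so $f$ is constant.

Suppose now that $G$ has rank one, and write $\omega(t)$ for $\omega(tH_0)$. For $c$ in a compact subset of $G$ and $t\ge0$, we have $ca_t=\kappa a_tb$ with $c\in\kappa P$ and $b$ bounded. Thus $|u(ca_t)-\widetilde f(c)|\lesssim\omega(t)$. If $n\in V$ and $|n|_V=e^{-t}$, the point $cna_t=ca_t\delta_tn$ lies at bounded distance from $ca_t$. It follows that
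$$|\widetilde f(cn)-\widetilde f(c)|\lesssim\omega\big(\log(1/|n|_V)\big)\qquad(|n|_V\le1).\tag{3.4}$$

If $q\le Q$, then $\omega(t)=o(e^{-t})$. By (3.4), $\widetilde f$ has zero derivative in every direction of $\mathfrak g_{-\alpha}$. This space generates the Lie algebra of $V$, so $\widetilde f$ is right invariant under $V$ and $P$. Again $f$ is constant.

If $q>Q$, we use that $\ell$ is exponential. Condition (3.1) then gives $w(tH_0)\lesssim e^{-\beta t}$ for some $Q/q<\beta<1$. By (3.4), $f$ is $\beta$-Hölder on $G/P$, and Theorem B gives $\|\mathcal Pf\|_{M_p}\lesssim1$. By (3.2), (3.3) and Lemma 2.4, the function $u-\mathcal Pf$ and its derivatives up to order $k$ are $O(e^{-\beta t})$ on $Ka_tK$. They belong to $L_q(G)$, and Proposition 1.2 completes the proof of i). ∎

### 3.2. The order of differentiation

Assume i), and suppose that $k\le D/q$. We reduce to a Euclidean counterexample in the spirit of [Sl].

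Let $I\subset\mathfrak g\setminus\{0\}$ be a closed cube, and let $\sigma$ be smooth and supported in $I$. For small $\epsilon$, the symbol $m_\epsilon(e^X)=\sigma(X/\epsilon)$ satisfies $(\star)$ with $C_{\rm hm}\lesssim\|\sigma\|_{\mathcal C^k}$. Moreover $m_\epsilon(e^{-\epsilon x}e^{\epsilon z})\to\sigma(z-x)$ as $\epsilon\to0$. By (T1), $\sigma$ is a multiplier of $L_{p'}(\mathbf R^D)$ with norm $\lesssim\|\sigma\|_{\mathcal C^k}$. Testing on a Schwartz function whose Fourier transform is $1$ on $I$, we obtain
$$\|\widehat\sigma\|_{p'}\lesssim\|\sigma\|_{\mathcal C^k}.$$

Split $I$ into $J$ equal cubes, and choose distinct large integers $l_1,\dots,l_J$. Fix a nonzero bump function $\phi\ge0$. In the $i$-th cube, place $\approx2^{l_iD}/J$ disjointly supported bumps $\pm2^{-l_ik}\phi(2^{l_i}(\cdot-c))$, with independent signs. Their sum $\sigma$ satisfies $\|\sigma\|_{\mathcal C^k}\lesssim1$.

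For a small constant $c_0$, Khintchine's inequality gives
$$\mathbf E|\widehat\sigma(x)|^{p'}\gtrsim\big(J^{-1}2^{-l_i(D+2k)}\big)^{p'/2}\qquad\text{when }c_02^{l_i-1}<|x|\le c_02^{l_i}.$$
These shells are disjoint, so
$$\mathbf E\|\widehat\sigma\|_{p'}^{p'}\gtrsim J^{-p'/2}\sum_{i=1}^J2^{l_ip'(D/q-k)}\ge J^{1-p'/2}.$$
Since $p'<2$, this is unbounded in $J$, a contradiction. ∎

### 3.3. The rate of decay

Assume i). We prove (3.1), in any rank.

Let $V$ be the unipotent group opposite to $N$, with exponential coordinates $X_\alpha\in\mathfrak g_{-\alpha}$, $\alpha>0$. Let $U$ be the box $\{|X_\alpha|\le1\text{ for all }\alpha\}$. For $H\in\mathfrak a^+$, put
$$U_H=e^HUe^{-H}\subset U,\qquad J_H=e^{2\rho(H)}.$$
Both $U_H$ and $U_H^2$ have measure $\approx1/J_H$. Choose a maximal set $Y_H\subset U$ such that the sets $yU_H$, $y\in Y_H$, are disjoint. Then $|Y_H|\approx J_H$.

Fix a lattice in $\mathfrak a$, and let $\Lambda$ be any finite set of its points in $\mathfrak a^+$. It suffices to bound $\sum_{H\in\Lambda}w(H)^qJ_H$ independently of $\Lambda$.

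**A. The symbols.** Let $\phi\ge0$ be a nonzero smooth function supported in $U$. Let $\chi$ be a smooth function on $\mathfrak a$ with small support and $\chi(0)=1$. Define $\Psi\in\mathcal C_c^\infty(G)$ by $\Psi(ne^H\kappa)=\phi(n)\chi(H)$. For signs $\epsilon_{H,y}$, put
$$m(g)=\sum_{H\in\Lambda}\sum_{y\in Y_H}\epsilon_{H,y}\,w(H)\,\Psi(e^{-H}y^{-1}g).$$
The summands have disjoint supports, on which $|H(g)-H|\lesssim1$. By left invariance of $d^\gamma$, the symbol $m$ satisfies $(\star)$ with a constant independent of $\Lambda$ and of the signs.

Consider the Schur multiplier $m(x^{-1}ne^H)$ with rows $x\in U$ and columns $(n,H)\in U^3\times\Lambda$. By i) and (T1), it is uniformly bounded on $S_{p'}$. Let $W_{H,y}$ be the operator whose kernel is $\phi(e^{-H}y^{-1}x^{-1}ne^H)$ on the columns indexed by $H$, and zero on the others. These kernels have disjoint supports, and $\|W_{H,y}\|_2^2\approx1/J_H$.

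Given $b_H,c_H\ge0$, apply the multiplier to the rank one kernel $(x,n,H)\mapsto b_H$. The result is $\sum\epsilon_{H,y}b_Hw(H)W_{H,y}$. Pairing it with $W=\sum\epsilon_{H,y}c_HW_{H,y}$ and averaging over the signs gives
$$\sum_Hb_Hc_Hw(H)\lesssim\|b\|_{\ell_2}\ \mathbf E\|W\|_p.\tag{3.5}$$
We claim that
$$\mathbf E\|W\|_p\lesssim\Big(\sum_Hc_H^pJ_H^{1-p/2}\Big)^{1/p}.\tag{3.6}$$
Since $\frac12+\frac1p+\frac1q=1$, optimizing over $b$ and $c$ in (3.5) then gives $\|w(H)J_H^{1/q}\|_{\ell_q(\Lambda)}\lesssim1$, as required.

By the noncommutative Khintchine inequality [LP], it suffices to bound the $S_p$-norms of the column and row square functions of the family $(c_HW_{H,y})$ by the right side of (3.6).

**B. The column estimate.** The operators $C_H=\sum_yW_{H,y}^*W_{H,y}$ act on mutually orthogonal subspaces. The kernel of $C_H$ is uniformly bounded and vanishes unless $n^{-1}n'\in U_H^2$. Hence $\|C_H\|_\infty\lesssim1/J_H$ and $\operatorname{tr}C_H\lesssim1$. It follows that
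$$\operatorname{tr}\Big(\sum_Hc_H^2C_H\Big)^{p/2}\lesssim\sum_Hc_H^pJ_H^{1-p/2}.$$

**C. The row estimate.** Put $R_H=J_H\sum_yW_{H,y}W_{H,y}^*$. We need the Hardy inequality
$$\Big\|\sum_Ht_HR_H\Big\|_s^s\lesssim_s\sum_H|t_H|^sJ_H\qquad(1\le s<\infty),\tag{3.7}$$
which is then applied with $s=p/2$ and $t_H=c_H^2/J_H$. By interpolation, it suffices to treat integers $s$ and $t_H\ge0$. The case $s=1$ holds because $\operatorname{tr}R_H\approx J_H$.

The kernel of $R_H$ is symmetric, and
$$0\le R_H(x,x')\lesssim\sum_{y\in Y_H}\mathbf 1_{xyU_H^2y^{-1}}(x').\tag{3.8}$$
In particular, its row integrals are uniformly bounded.

Let $g_1,g_2\in V$. By the Baker–Campbell–Hausdorff formula, the $\alpha$-coordinate of $g_1e^Xg_2$ equals $X_\alpha$ plus a function of the coordinates of $X$ of lower height. So on $g_1U_H^2g_2$, once the coordinates of lower height are fixed, the $\alpha$-coordinate lies in a ball of radius $\lesssim e^{-\alpha(H)}$. Fubini's theorem gives, for all $g_i\in V$,
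$$|g_1U_H^2g_2\cap g_3U_{H'}^2g_4|\lesssim\prod_{\alpha>0}\min\{e^{-\alpha(H)},e^{-\alpha(H')}\}^{m_\alpha}\le(J_HJ_{H'})^{-1/2}e^{-c|H-H'|},$$
with $c>0$ because the roots span $\mathfrak a^*$. By (3.8), the kernel of $R_HR_{H'}$ is therefore $\lesssim(J_HJ_{H'})^{1/2}e^{-c|H-H'|}$.

For $s\ge2$, apply this bound to two cyclically consecutive factors of $\operatorname{tr}(R_{H_1}\cdots R_{H_s})$, and bound the others by their row integrals. The geometric mean of the $s$ resulting estimates is
$$\operatorname{tr}(R_{H_1}\cdots R_{H_s})\lesssim\prod_{i=1}^sJ_{H_i}^{1/s}e^{-c|H_i-H_{i+1}|/s},\qquad H_{s+1}=H_1.$$
Now use $\prod_it_{H_i}J_{H_i}^{1/s}\le\sum_it_{H_i}^sJ_{H_i}$. In the $i$-th term, the sum over the indices other than $H_i$ is bounded, thanks to the exponential factors. This proves (3.7), and Theorem A follows. ∎

## 4. Final comments

**A. General weights in rank one.** The implication i) ⇒ ii) was proved for every weight. In the converse, we used that $\ell$ is exponential only when $q>Q$, and only through the bound $w(tH_0)\lesssim e^{-\beta t}$ with $\beta>Q/q$. That bound holds whenever $\ell^{-k}\in L_{q-\varepsilon}$ at infinity for some $\varepsilon>0$. So the criterion for the full range $1<p<\infty$, stated after Theorem A, holds for all weights in all ranks.

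At the endpoint, the equivalence can fail. Let $G=\mathrm{SL}_2(\mathbf R)$, so that $G/P$ is a circle and $Q=1$. Let $r_j$ be a Rudin–Shapiro polynomial with spectrum $[2^j,2^{j+1})\cap\mathbf Z$, coefficients $\pm2^{-j/2}$ and $\|r_j\|_\infty\lesssim1$. Put
$$f=\sum_{j\ge1}2^{-j/q}j^{-1/2}r_j,\qquad w(t)=e^{-t/q}(1+t)^{-1/2}.$$
By Bernstein's inequality, the oscillation of $f$ at scale $e^{-t}$ is $O(w(t))$. The proof of Lemma 2.4 gives $|d^\gamma\mathcal Pf|\lesssim w(t)$ on $Ka_tK$ for $|\gamma|\ge1$. Thus $\mathcal Pf$ satisfies $(\star)$ with $\ell=w^{-1/k}$ at infinity, and (3.1) holds because $q>2$.

Suppose that $\|\mathcal Pf\|_{M_p}<\infty$. Apply (T1) to $\mathcal Pf(\kappa_1^{-1}\kappa_2a_t)$ on $K\times K$, let $t\to\infty$, and test on the constant kernel. We get $\widehat f\in\ell_{p'}$. But $\sum|\widehat f|^{p'}=\sum_jj^{-p'/2}=\infty$.

Since $f$ is $1/q$-Hölder, the exponent in Theorem B is also sharp for $\mathrm{SL}_2(\mathbf R)$. We do not know the exact endpoint condition for nonexponential weights when $q>Q$.

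**B. The meaning of sharpness.** Theorem A characterizes Mikhlin conditions, not individual multipliers. Symbols with more structure can decay much more slowly. For example, Lai and Liu [LL] construct slowly decaying $K$-biinvariant Schur $S_4$-multipliers on $\mathrm{SL}_3(\mathbf R)$. Our lower bounds concern completely bounded norms and Schur multipliers. We have not decided whether ii) is also necessary for plain $L_p$-boundedness.
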